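\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,microtype,hyperref,parskip}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sgn}{sgn}

\title[Approximate $\vee$-systems and the weak Dirac problem]{Approximate $\vee$-systems and the weak Dirac problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

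\begin{document}

\begin{abstract}
The Miyaoka--Yau inequality for line arrangements is attained by arbitrarily large complex arrangements. Its real equality cases are the Euclidean $\vee$-systems. We prove that large real arrangements cannot even approach equality. There is an absolute constant $c>0$ such that $n$ real lines, fewer than $2n/3$ of them through any point, have at least $n(n+3)/3+cn^2$ incidences with their intersection points, with the three Platonic mirror arrangements as the only exceptions. As a consequence, every large non-collinear set of $n$ points in the real plane has a point on at least $(1/3+c)n$ connecting lines. This passes the bound $n/3$ in the weak Dirac problem, which is optimal over $\mathbb C$. For arbitrary weights, we show that a tight frame of short vectors in $\R^3$ which is almost a $\vee$-system is almost reducible.
\end{abstract}

\maketitle

\section{Introduction}

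Hirzebruch \cite{Hir} discovered that the Miyaoka--Yau inequality for algebraic surfaces restricts the combinatorics of line arrangements. The form of this restriction that concerns us is due to Langer \cite{Lan}. Let $\mH$ be an arrangement of $n$ lines in $\CP^2$, let $t_m$ be the number of points on exactly $m\geq2$ of them, and put
\[
I(\mH)=\sum_{m\geq2}m\,t_m .
\]
If every point lies on fewer than $2n/3$ of the lines, then
\begin{equation}\label{eq:langer}
I(\mH)\geq\frac{n(n+3)}{3}.
\end{equation}
The arrangements $(x^k-y^k)(y^k-z^k)(z^k-x^k)=0$ attain equality for all $k\geq2$.

Inequality~\eqref{eq:langer} gives the best bound known to us in a classical problem about the real plane. Dirac \cite{Dir} asked whether every non-collinear set of $n$ points has a point on about $n/2$ of its connecting lines. The \emph{weak Dirac problem} asks for a linear bound. The first such bounds were found by Beck \cite{Beck} and Szemer\'edi--Trotter \cite{ST}, and Payne--Wood \cite{PW} obtained $n/37$. Han \cite{Han} observed that Langer's work gives $n/3+1$; see also \cite{dZ}. By the examples above, no argument valid over $\mathbb C$ can do better.

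With weights on the lines, \eqref{eq:langer} becomes the inequality $Q\leq0$ for the Hirzebruch quadratic form \cite{Pan09,dBP1,dBP2}. De Borbon, Panov and Veselov \cite{dBPV} identified its real equality cases with the irreducible Euclidean $\vee$-systems. For equal weights these are the mirror arrangements $A_3$, $B_3$, $H_3$ of the Platonic solids, by a theorem of Panov \cite{Pan18} which de Borbon \cite{dB} reproved using the round metric. For general weights, de Borbon and Veselov \cite{dBV} showed that there are finitely many such arrangements, and Panov \cite{Pan26} showed that they have at most $186$ lines.

These theorems concern exact equality, and they improve \eqref{eq:langer} only by a bounded amount. In particular, \cite{dBV,Pan26} start from a linear bound on the number of double points, which comes from exact orthogonality. Near equality the lines at a double point are only nearly orthogonal, and this bound is lost. In this paper we deal with near equality.

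\subsection{Main results}

Call an arrangement of $n\geq2$ lines \emph{stable} if every point lies on fewer than $2n/3$ of them.

\begin{theorem}\label{thm:gap}
There is an absolute constant $c>0$ with the following property. If $\mH$ is a stable arrangement of $n$ lines in $\RP^2$ which is not projectively equivalent to $A_3$, $B_3$ or $H_3$, then
\[
I(\mH)\geq\frac{n(n+3)}{3}+cn^2 .
\]
\end{theorem}

By duality we obtain the following, with the same $c$.

\begin{corollary}\label{cor:dirac}
Let $P\subset\RP^2$ be a non-collinear set of $n>15$ points.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Some point of $P$ lies on at least $(\frac13+c)n+1$ lines spanned by $P$.
\item If fewer than $2n/3$ points of $P$ are collinear, then $P$ spans at least $(\frac19+\frac c3)n^2$ lines.
\end{enumerate}
\end{corollary}

Part (ii) improves the constant $1/9$ of de Zeeuw \cite{dZ}.

A foliation of degree $d\geq1$ on $\CP^2$ has at most $3d$ invariant lines, and this is sharp \cite{AGL,MP}. The real problem was studied by Art\'es, Gr\"unbaum and Llibre \cite{AGL}. We show that its growth rate is smaller.

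\begin{corollary}\label{cor:foliation}
A real foliation of degree $d\geq6$ on the projective plane has at most $3d/(1+3c)$ real invariant lines.
\end{corollary}

Our second theorem allows arbitrary weights. Recall that non-zero vectors $\alpha_1,\dots,\alpha_n\in\R^3$ form a \emph{normalized tight frame} if $\sum\alpha_i\otimes\alpha_i=\Id$. We always take them to be pairwise non-proportional. By \cite[Section~6]{dBPV}, such a frame satisfies $Q(|\alpha_1|^2,\dots,|\alpha_n|^2)\leq0$, with equality exactly for $\vee$-systems. We call the frame \emph{$\eta$-irreducible} if
\[
\sum_i|\alpha_i|^2\,\bigl|\sin 2\angle(\alpha_i,x)\bigr|\geq\eta\qquad\text{for all }x\neq0 .
\]
The sum vanishes precisely when every $\alpha_i$ is parallel or orthogonal to $x$.

\begin{theorem}\label{thm:weights}
For every $\eta>0$ there is $\delta>0$ such that every $\eta$-irreducible normalized tight frame in $\R^3$ with all $|\alpha_i|^2\leq\delta$ satisfies $Q(|\alpha_1|^2,\dots,|\alpha_n|^2)\leq-\delta$.
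\end{theorem}

Theorem~\ref{thm:gap} is not a special case, because the frame attached to a stable arrangement may be almost reducible.

These results do not settle Dirac's question. The constants $c$ and $\delta$ come from compactness arguments and we have not computed them. The $k$ sides and $k$ axes of a regular $k$-gon have $I=3n^2/8+3n/4$ with $n=2k$, so $c\leq1/24$.

\subsection{Outline of the paper}

Section~\ref{sec:Q} recalls how $-Q$ is written as a sum of squares over the vertices, and collects elementary facts. Section~\ref{sec:fol} shows that an arrangement with few chambers is mostly tangent to a foliation of low degree, and applies the Poincar\'e--Hopf theorem to it.

Sections~\ref{sec:comb}--\ref{sec:pencils} prove Theorem~\ref{thm:gap}. Near equality, the foliation forces almost every chamber to be a triangle with one double vertex (Section~\ref{sec:comb}). The lines through almost every vertex are then equally spaced (Section~\ref{sec:local}). This produces three large pencils which behave like a finite subgroup of $\R$ or $\R^*$, and there is no large subgroup of this kind (Section~\ref{sec:pencils}). The corollaries are deduced in Section~\ref{sec:cor}.

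Section~\ref{sec:weights} proves Theorem~\ref{thm:weights}. It rests on a quantity which is almost monotone across a thin lune.

\section{The Hirzebruch quadratic form}\label{sec:Q}

This section fixes notation and recalls the identity from \cite{dBP2,dBPV} on which both theorems depend.

\subsection{A sum of squares}

Let $\mH=\{H_1,\dots,H_n\}$ be an arrangement in $\RP^2$. A \emph{vertex} is a point $p$ on $m(p)\geq2$ lines. It is \emph{double} if $m(p)=2$ and \emph{multiple} otherwise. Let $V$ be the number of vertices and $\sigma_i$ the number of multiple vertices on $H_i$. A \emph{pencil} is a set of concurrent lines. The Hirzebruch quadratic form is given by
\[
-4Q(w)=\sum_i(\sigma_i-1)w_i^2+2\sum_{\text{double}}w_iw_j-\frac13\Bigl(\sum_iw_i\Bigr)^2 ,
\]
where the middle sum runs over the double vertices $H_i\cap H_j$; see \cite[Section~3.1]{dBPV}. In particular $-4Q(1,\dots,1)=I-n(n+3)/3$.

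Give $\RP^2$ the round metric. Let $e_i$ be a unit normal to $H_i$, and let $\theta_{ij}$ be the angle between $H_i$ and $H_j$. At a vertex $p$, measure the angles $\theta_j$ of the lines through $p$ from any reference direction, and put
\[
W(p)=\sum_{H_j\ni p}w_j,\qquad z(p)=\sum_{H_j\ni p}w_je^{2\ii\theta_j},\qquad\zeta(p)=\sum_{H_j\ni p}e^{2\ii\theta_j}.
\]
The moduli of $z(p)$ and $\zeta(p)$ do not depend on the reference direction.

\begin{lemma}[{\cite[Section~6.4]{dBPV}}]\label{lem:sos}
If $\sum w_i\,e_i\otimes e_i=\Id$ with $w_i>0$, then
\[
-4Q(w)=\sum_{\textup{multiple}}|z(p)|^2+4\sum_{\textup{double}}w_iw_j\cos^2\theta_{ij},\qquad\sum_{\textup{multiple}}W(p)^2\leq12-4Q(w).
\]
\end{lemma}

\begin{proof}
We have $\sum_{i,j}w_iw_j\cos^2\theta_{ij}=3$ and $\sum_{i,j}w_iw_j=9$. Grouping the pairs by vertices gives
\begin{align*}
3&=\tfrac12\sum_{\text{multiple}}\bigl(W^2+|z|^2\bigr)+2\sum_{\text{double}}w_iw_j\cos^2\theta_{ij}-\sum_i(\sigma_i-1)w_i^2,\\
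9&=\sum_{\text{multiple}}W^2+2\sum_{\text{double}}w_iw_j-\sum_i(\sigma_i-1)w_i^2 .
\end{align*}
Subtract the second line from twice the first to get the identity. The inequality follows from the second line and the definition of $Q$.
\end{proof}

Suppose that $\mH$ is stable. Then $n\geq4$, so the weights $w_i=3/n$ are less than $1$, and they add up to less than $2$ at each vertex. Barthe's theorem (\cite{Bar}, \cite[Section~5.3]{dBPV}) states that under these conditions a projective transformation achieves $\sum w_ie_i\otimes e_i=\Id$. We always put stable arrangements in this position. Lemma~\ref{lem:sos} then reads
\begin{equation}\label{eq:defect}
I-\frac{n(n+3)}3=\sum_p|\zeta(p)|^2 ,
\end{equation}
where the sum is over all vertices.

\begin{corollary}\label{cor:langer}
\textup{(i)} A stable real arrangement satisfies \eqref{eq:langer}, and the inequality is strict unless the arrangement is $A_3$, $B_3$ or $H_3$.

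\textup{(ii)} If $n$ real lines do not form a pencil, then one of them contains at least $n/3$ vertices.
\end{corollary}

\begin{proof}
In the case of equality, the normals form an irreducible $\vee$-system of vectors of equal length, and \cite[Corollary~1.4]{dBPV} applies. Part (ii) follows from (i) for stable arrangements. Otherwise some vertex lies on at least $2n/3$ lines, and any line missing it has at least $2n/3$ vertices.
\end{proof}

\subsection{Elementary facts}

Suppose that $\mH$ is not a pencil. It divides $\RP^2$ into $f$ chambers, with $I$ edges. If $s(C)$ is the number of sides of a chamber $C$, Euler's formula gives Melchior's relation
\begin{equation}\label{eq:euler}
f=1+I-V,\qquad 0\leq\sum_C\bigl(s(C)-3\bigr)=3V-I-3=t_2-3-\sum_{m\geq4}(m-3)t_m .
\end{equation}
Counting pairs of lines gives $\sum_pm(p)^2\leq2n^2$. By the Cauchy--Schwarz inequality, every set $X$ of vertices therefore satisfies
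\begin{equation}\label{eq:cs}
\sum_{p\in X}m(p)\leq n\sqrt{2|X|}.
\end{equation}

\begin{lemma}\label{lem:big}
If a vertex has multiplicity between $n/2$ and $2n/3$, then $I\geq3n^2/8$.
\end{lemma}

\begin{proof}
Let $k$ lines miss this vertex. Each other vertex on the $n-k$ lines through it lies on some number $j\geq1$ of these $k$ lines. We have $\sum j=k(n-k)$ and $\sum\binom j2\leq\binom k2$. Since $j+1\geq2j-\binom j2$, we get $I\geq2k(n-k)-k^2/2$. This is concave in $k$, and it is at least $3n^2/8$ at $k=n/3$ and at $k=n/2$.
\end{proof}

We regard the normal directions as points of a second copy of $\RP^2$.

\begin{lemma}\label{lem:atoms}
Let $\mu$ be a finite measure without atoms on $\RP^2$, and let $\psi\in[0,\pi/2]$. Then the set of pairs at distance $\psi$ has $\mu\otimes\mu$-measure zero.
\end{lemma}

\begin{proof}
The circles of radius $\psi$ about two distinct points have finite intersection. So only countably many of these circles have positive measure. Now apply Fubini's theorem.
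\end{proof}

\section{Real foliations with many invariant lines}\label{sec:fol}

This section bounds the number of multiple vertices of an arrangement with few chambers. The link between equality in \eqref{eq:langer} and foliations with $3d$ invariant lines is known; see \cite{MP} and the discussion at the end of \cite{Pan18}. That discussion also records Pereira's observation that real arrangements arising in this way are simplicial.

\subsection{An index count}

A \emph{real foliation of degree $d$} is given by a map $v:\R^3\to\R^3$, with homogeneous polynomial components of degree $d$, such that $x\times v(x)$ has finitely many zeros in $\CP^2$. These zeros are the \emph{singular points}. A line is \emph{invariant} if $v$ maps the corresponding plane to itself.

In an affine chart, $v$ modulo $x$ is a polynomial vector field. Let $\nu(p)$ be the intersection number of its two components at a singular point $p$. Let $\ind(p)$ be its index if $p$ is real, and $0$ otherwise. Then
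\begin{equation}\label{eq:index}
\sum_p\nu(p)=d^2+d+1,\qquad\sum_p\ind(p)=1,\qquad|\ind(p)|\leq\sqrt{\nu(p)} .
\end{equation}
The first formula is standard \cite[Chapter~2]{Bru}. The second is the Poincar\'e--Hopf theorem for the tangential part of $v$ on $S^2$, whose antipodal zeros have equal indices. The third is proved in \cite{EL}.

\begin{lemma}\label{lem:PH}
Consider an arrangement of real invariant lines of a real foliation of degree $d$. Then each line contains at most $d+1$ vertices, and
\[
V\leq d^2+d+1,\qquad V-t_2\leq\tfrac12(d^2+d+2).
\]
\end{lemma}

\begin{proof}
Every vertex is a singular point. The components of $x\times v$ have degree $d+1$ and do not all vanish on any line. This gives the first two claims.

By \eqref{eq:index}, the numbers $\nu+\ind$ are non-negative and add up to $d^2+d+2$. At a multiple vertex the linear part of the vector field has three invariant directions, so it is scalar. If the scalar is non-zero, then $\nu=\ind=1$. If it is zero, then $\nu\geq4$ and $\nu+\ind\geq\nu-\sqrt\nu\geq2$. So each multiple vertex contributes at least $2$.
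\end{proof}

\begin{remark}
The last inequality is an equality for $A_3$, $B_3$ and $H_3$, with $d=2,3,5$.
\end{remark}

\subsection{Existence of a foliation}

\begin{theorem}[du Plessis--Wall {\cite[Theorem~3.2]{dPW}}]\label{thm:dPW}
Let $F=0$ be a reduced curve of degree $n$ in $\CP^2$ with total Tjurina number $\tau$. Let $r$ be the least degree of a non-zero homogeneous polynomial vector field $u$ with $u(F)=0$. Then
\[
\tau\leq(n-1)(n-1-r)+r^2 .
\]
If $s=2r+1-n$ is positive, the right-hand side can be decreased by $s(s+1)/2$.
\end{theorem}

\begin{proposition}\label{prop:fol}
Suppose that all multiplicities of $\mH$ are at most $n/2$ and that $I-V<(n-1)^2/4$. Then there are integers $d,k\geq0$ and a real foliation of degree $d$ for which all but at most $k$ lines of $\mH$ are invariant. Moreover, $r=d+k$ satisfies
\[
2r<n,\qquad r(n-1-r)\leq I-V,\qquad2k\leq3r-n+3 .
\]
\end{proposition}

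\begin{proof}
Apply Theorem~\ref{thm:dPW} to the product $F$ of the defining linear forms. Here
\[
\tau=\sum(m-1)^2t_m=n(n-1)-(I-V),
\]
so $I-V\geq r(n-1-r)$. If $s>0$, we even get
\[
I-V\geq\frac{(n-1)^2-s^2}4+\frac{s(s+1)}2,
\]
contrary to the hypothesis. Hence $2r<n$.

Since $F$ is real, $u$ can be chosen real. It is tangent to every plane of the arrangement. It is not a multiple of $x$, by Euler's identity. Write $x\times u=g\omega$, where $g$ is the greatest common divisor of the components, and let $k=\deg g$. Since $(x,\omega)=0$, we have $\omega=x\times v$ for a real $v$ of degree $d=r-k$, and $v$ defines a foliation. If $g$ does not vanish identically on $H_i$, then $\omega$ is parallel to $e_i$ along $H_i$, so $H_i$ is invariant.

Thus at least $n-k>n/2$ lines are invariant, and they do not form a pencil. Corollary~\ref{cor:langer}(ii) and Lemma~\ref{lem:PH} give $n-k\leq3(d+1)$. This is the last inequality.
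\end{proof}

\section{Almost extremal arrangements}\label{sec:comb}

A sequence of stable real arrangements is \emph{almost extremal} if $n\to\infty$ and $I=(\frac13+o(1))n^2$. Our aim is to show that no such sequence exists. In this section we determine the shape of a typical chamber.

\begin{proposition}\label{prop:comb}
For an almost extremal sequence the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item There are $(\frac1{18}+o(1))n^2$ multiple vertices.
\item $\sum_C(s(C)-3)=o(n^2)$.
\item All but $o(n^2)$ chambers are triangles with exactly one double vertex.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:big}, all multiplicities are eventually at most $n/2$. By \eqref{eq:euler},
\[
V\geq\bigl(\tfrac19-o(1)\bigr)n^2,\qquad I-V\leq\bigl(\tfrac29+o(1)\bigr)n^2 .
\]
So Proposition~\ref{prop:fol} applies, with $r\leq(\frac13+o(1))n$ and therefore $k=o(n)$. The non-invariant lines contain $o(n^2)$ vertices in total. Applying Lemma~\ref{lem:PH} to the other lines gives
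\[
V\leq\bigl(\tfrac19+o(1)\bigr)n^2,\qquad V-t_2\leq\bigl(\tfrac1{18}+o(1)\bigr)n^2 .
\]
Hence $V=(\frac19+o(1))n^2$ and $t_2\geq(\frac1{18}-o(1))n^2$. Now \eqref{eq:euler} gives (ii) and $f=(\frac29+o(1))n^2$. In particular, the non-triangular chambers have $o(n^2)$ sides in total.

An edge joining two double vertices cannot have a triangle on both sides. Otherwise the two triangles would fill a lune between the two lines crossing at the ends of the edge. Then all lines but one would pass through the tip of this lune, contradicting stability. So only $o(n^2)$ triangles have more than one double vertex.

Let $f_1$ be the number of triangles with exactly one double vertex. Counting corners at double vertices gives $4t_2=f_1+o(n^2)$. Since $f_1\leq f\leq4t_2+o(n^2)$, we obtain (iii) and $t_2=(\frac1{18}+o(1))n^2$. This gives (i).
\end{proof}

\section{The lines through a typical vertex}\label{sec:local}

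We now combine Proposition~\ref{prop:comb} with identity \eqref{eq:defect}. The comparison of adjacent angles below is modelled on Panov's argument in the case of exact equality \cite{Pan18}; see also \cite{dB}. Here we must also allow angles that tend to zero.

\begin{definition}
A chamber is \emph{$\eps$-regular} if it is a triangle of area at most $\eps$ with exactly one double vertex, and $|\zeta|\leq\eps$ at each of its vertices. Its \emph{hypotenuse} is the side opposite the double vertex. A vertex $p$ is \emph{$\eps$-good} if every chamber with a vertex at most two edges away from $p$ is $\eps$-regular.
\end{definition}

\begin{lemma}\label{lem:good}
For an almost extremal sequence there are $\eps_n\to0$ such that all but $o(n^2)$ vertices are $\eps_n$-good.
\end{lemma}

\begin{proof}
Fix $\eps>0$. At most $2\pi/\eps$ chambers have area greater than $\eps$. By \eqref{eq:defect}, only $o(n^2)$ vertices have $|\zeta|>\eps$, and by \eqref{eq:cs} they belong to $o(n^2)$ chambers. By Proposition~\ref{prop:comb}, the chambers which are not $\eps$-regular therefore have $o(n^2)$ vertices in total. By \eqref{eq:cs}, a set of $o(n^2)$ vertices has $o(n^2)$ neighbours. Apply this twice, and then let $\eps$ tend to zero sufficiently slowly.
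\end{proof}

Let $pq$ be the common hypotenuse of two $\eps$-regular chambers. Write $\gamma_p$ for the sum of their angles at $p$, and $\gamma_q$ for the sum at $q$. The angles at the two double vertices are $\pi/2+O(\eps)$, and the areas are small. Hence
\begin{equation}\label{eq:hyp}
\gamma_p+\gamma_q=\pi+O(\eps).
\end{equation}
We also have
\begin{equation}\label{eq:arc}
\gamma_q\leq\pi-\arccos\frac{1+\eps}{m(q)-1}.
\end{equation}
To see this, we may assume that $\gamma_q>\pi/2$. The $m(q)-1$ terms of $\zeta(q)$ which do not come from the line $pq$ lie in an arc of length $2\pi-2\gamma_q$. Projecting to the bisector of this arc gives $(m(q)-1)\cos(\pi-\gamma_q)-1\leq\eps$.

Suppose that all chambers at a multiple vertex $p$ are $\eps$-regular. Then every second edge at $p$ is a hypotenuse, and the $m(p)$ corresponding numbers $\gamma_p$ add up to $2\pi$. By \eqref{eq:hyp} and \eqref{eq:arc}, each is at least $\pi/3-O(\eps)$. So $m(p)\leq6$ when $\eps$ is small.

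\begin{proposition}\label{prop:star}
For every $\eta>0$ there is $\eps>0$ such that every $\eps$-good vertex has multiplicity $m\in\{2,3,4,6\}$, and the angles between consecutive lines through it are within $\eta$ of $\pi/m$.
\end{proposition}

\begin{proof}
The claim is clear for double vertices. Suppose that it fails for a sequence of multiple $\eps$-good vertices $p$ with $\eps\to0$. Call a vertex \emph{near} if it is at most two edges away from $p$. Near vertices have multiplicity at most $6$. So we may assume that the chambers at near vertices form a fixed pattern and that all their angles converge. We work with the limiting angles, which may be zero.

At a vertex $q$ of one of these chambers we have the following facts.
\begin{itemize}
\item If $m(q)=3$, all angles at $q$ equal $60^\circ$, because three unit vectors with zero sum are equally spaced.
\item If $m(q)=4$, any two consecutive angles at $q$ add up to $90^\circ$. Indeed, among four cyclically ordered unit vectors with zero sum, the first is opposite to the third and the second to the fourth.
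\item If $m(q)\geq5$, then $\gamma_q\leq\pi-\arccos\frac14<105^\circ$ by \eqref{eq:arc}.
\end{itemize}
Let $p'$ be a near multiple vertex. These facts and \eqref{eq:hyp} give an alternative for each hypotenuse at $p'$:
\begin{equation}\label{eq:alt}
\text{either both adjacent angles at $p'$ equal $30^\circ$, or }\gamma_{p'}>75^\circ .
\end{equation}

\emph{Multiplicity $6$.} The six numbers $\gamma_{p'}$ have mean $60^\circ$. By \eqref{eq:alt}, all angles at $p'$ equal $30^\circ$.

\emph{Multiplicity $5$.} The five numbers $\gamma_{p'}$ have mean $72^\circ$, so some hypotenuse has two adjacent angles of $30^\circ$. The three corresponding terms of $\zeta(p')$ add up to a vector of length $2$. The other two terms must both be opposite to it. So the angles at $p'$ are $30^\circ,30^\circ,60^\circ,0^\circ,60^\circ$, repeated twice. The chamber with angle $0^\circ$ has a hypotenuse whose adjacent angles are $0^\circ$ and $60^\circ$. This contradicts \eqref{eq:alt}, so no near vertex has multiplicity $5$.

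It remains to treat $m(p)=4$. Take a chamber at $p$, with angle $\beta$ at $p$ and double vertex $o$. The four chambers at $o$ form a quadrilateral $p_1p_2p_3p_4$ with $p_1=p$, numbered so that the given chamber is $op_1p_2$. Its vertices are near, and its sides are hypotenuses.

If $m(p_k)=4$, then $\gamma=90^\circ$ at both ends of $p_kp_{k+1}$. This excludes multiplicities $3$ and $6$ at $p_{k+1}$. So all four vertices have multiplicity $4$. It follows that each triangle $op_kp_{k+1}$ has angle $\beta$ at $p_k$ and $90^\circ-\beta$ at $p_{k+1}$. Before passing to the limit, the spherical sine rule gives
\[
\prod_k\sin\angle op_kp_{k+1}=\prod_k\sin\angle op_{k+1}p_k .
\]
Hence $\sin^4\beta=\cos^4\beta$, and $\beta=45^\circ$.

In every case all limiting angles at $p$ equal $\pi/m(p)$, which is a contradiction.
\end{proof}

\section{Three pencils, Theorem~\ref{thm:gap}}\label{sec:pencils}

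The structure found in Section~\ref{sec:local} occurs in the plane tilings with angles $(\frac\pi2,\frac\pi3,\frac\pi6)$ and $(\frac\pi2,\frac\pi4,\frac\pi4)$, so it cannot be excluded locally. We use the curvature of the sphere to find large pencils, and the order of $\R$ to exclude them.

\subsection{An additive lemma}

\begin{lemma}\label{lem:sum}
Let $G$ be $(\R,+)$ or $(\R^*,\cdot)$, written multiplicatively. Let $A,B,C\subset G$ be finite sets depending on $n$, with $|A|$ and $|B|$ of order $n$. If $ab\in C$ for all but $o(n^2)$ pairs $(a,b)\in A\times B$, then $|C|\geq|A|+|B|-o(n)$.
\end{lemma}

\begin{proof}
Let $h:G\to\R$ be the identity or $\log|\cdot|$. It is a homomorphism whose fibres have at most two elements. Choose $A'\subset A$ and $B'\subset B$, each omitting $o(n)$ elements, so that each of their elements occurs in only $o(n)$ exceptional pairs. Let $a_0$ minimize $h$ on $A'$, and let $b_0$ maximize $h$ on $B'$. Then $h\leq h(a_0b_0)$ on $a_0B'$ and $h\geq h(a_0b_0)$ on $A'b_0$. So these two sets share at most two elements. All but $o(n)$ of their elements lie in $C$.
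\end{proof}

\subsection{Large pencils}

Suppose that we have an almost extremal sequence. Call a vertex \emph{good} if it is $\eps_n$-good, with $\eps_n$ as in Lemma~\ref{lem:good}. For a direction $y$, let $R_y$ be the rotation by $\pi$ about $y$. Proposition~\ref{prop:star} has the following consequence.
\begin{itemize}
\item[$(*)$] If two lines with normals $x,y$ meet at a good vertex, then their angle is at least $\pi/6-o(1)$, and some line through this vertex has its normal within $o(1)$ of $R_y(x)$.
\end{itemize}

At each good multiple vertex choose three consecutive lines, in order. Pass to a subsequence along which
\[
\frac1n\sum_i\delta_{[e_i]}\to\mu,\qquad\frac1{n^2}\sum_{\text{chosen }(i,j,k)}\delta_{([e_i],[e_j],[e_k])}\to\rho
\]
weakly. The measure $\rho$ has mass $1/18$. Distinct vertices give distinct pairs of lines, so each two-dimensional marginal of $\rho$ is at most $\mu\otimes\mu$.

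\begin{lemma}\label{lem:atom}
The measure $\rho$ has an atom $(x,y,z)$. The points $x,y,z$ are distinct atoms of $\mu$, and $z=R_y(x)$.
\end{lemma}

\begin{proof}
On the support of $\rho$ we have $z=R_y(x)$, and the three mutual distances belong to $\{\frac\pi6,\frac\pi4,\frac\pi3,\frac\pi2\}$. Apply Lemma~\ref{lem:atoms} to the non-atomic part of $\mu$. It shows that for $\rho$-almost every triple, at least two entries are atoms of $\mu$. Any two entries determine the third up to two possibilities. So $\rho$ is carried by a countable set, and it has an atom. The bound on the marginals shows that all three entries of this atom are atoms of $\mu$.
\end{proof}

Let $S_x,S_y,S_z$ be the sets of lines whose normals lie within $\kappa_n$ of $x,y,z$ respectively. If $\kappa_n\to0$ sufficiently slowly, then:
\begin{enumerate}[label=\textup{(S\arabic*)}]
\item $|S_x|=(\mu(\{x\})+o(1))n$, and similarly for $y$ and $z$;
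\item the number of chosen triples in $S_x\times S_y\times S_z$ has order $n^2$;
\item any set of lines whose normals tend uniformly to $x$ has only $o(n)$ members outside $S_x$, and similarly for $y$ and $z$.
\end{enumerate}
Here (S3) follows from (S1) and weak convergence. Removing $o(n)$ lines from these sets preserves all three properties.

\begin{lemma}\label{lem:pencil}
After removing $o(n)$ lines, $S_x,S_y,S_z$ are pencils with distinct centres.
\end{lemma}

\begin{proof}
By $(*)$, two lines of $S_x$ never meet at a good vertex. So $I(S_x)=o(n^2)$ by \eqref{eq:cs}. By Corollary~\ref{cor:langer}(i), the arrangement $S_x$ is not stable, so at least two thirds of its lines pass through one point. Each line of $S_x$ missing this point contributes at least $\frac23|S_x|$ to $I(S_x)$. Hence there are $o(n)$ such lines. The same holds for $S_y$ and $S_z$. If two centres coincided, all the triples in (S2) would come from a single vertex.
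\end{proof}

\subsection{Proof of Theorem~\ref{thm:gap}}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Suppose that the theorem is false. Then there is a sequence of stable arrangements, other than $A_3,B_3,H_3$, for which $n^{-2}(I-n(n+3)/3)\to0$. By Corollary~\ref{cor:langer}(i), $I-n(n+3)/3$ is a positive multiple of $1/3$. So $n\to\infty$, and the sequence is almost extremal.

Take the pencils of Lemma~\ref{lem:pencil}, and remove from them any line joining two centres. Distinct pairs in $S_x\times S_y$ meet at distinct vertices, so all but $o(n^2)$ of these pairs meet at good vertices. By $(*)$, each such vertex lies on a line whose normal tends to $z$. By (S3), only $o(n)$ of these lines are outside $S_z$, and together they contain $o(n^2)$ vertices. Thus all but $o(n^2)$ pairs in $S_x\times S_y$ meet on a line of $S_z$. Since $R_y(z)=x$, the same argument shows that all but $o(n^2)$ pairs in $S_z\times S_y$ meet on a line of $S_x$.

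If the three centres are not collinear, choose homogeneous coordinates in which the lines of the three pencils are $X=aY$, $Y=bZ$ and $X=cZ$, with $a,b,c\in\R^*$. Three such lines are concurrent exactly when $c=ab$. If the centres are collinear, choose affine coordinates in which the lines are $X=a$, $Y=b$ and $X+Y=c$. Then concurrency means $c=a+b$.

In either case, let $A,B,C$ be the three sets of parameters. Lemma~\ref{lem:sum}, applied to $(A,B,C)$ and to $(C,B^{-1},A)$, gives
\[
|S_z|\geq|S_x|+|S_y|-o(n),\qquad|S_x|\geq|S_z|+|S_y|-o(n).
\]
Hence $|S_y|=o(n)$, contradicting (S1).
\end{proof}

\section{Proofs of Corollaries~\ref{cor:dirac} and~\ref{cor:foliation}}\label{sec:cor}

Recall that $c\leq1/24$, and that $A_3,B_3,H_3$ have at most $15$ lines.

\begin{proof}[Proof of Corollary~\ref{cor:dirac}]
Let $\mH$ be the arrangement dual to $P$. If $\mH$ is stable, then by Theorem~\ref{thm:gap} some line contains at least $I/n\geq(\frac13+c)n+1$ vertices. Moreover, $V\geq I/3$ by \eqref{eq:euler}, which gives (ii). If $\mH$ is not stable, a line missing a vertex of maximal multiplicity contains at least $2n/3\geq(\frac13+c)n+1$ vertices.
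\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:foliation}]
Let $v$ define the foliation, and take $n$ real invariant lines. Since $3d/(1+3c)\geq\max(16,d+1)$, we may assume that $n>15$.

Suppose that the lines all pass through a point $p$. Then the form $\det(x,v(x),p)$ of degree $d+1$ vanishes on each of them. It is not identically zero, because otherwise $x\times v$ would be a polynomial multiple of $x\times p$, forcing $d=0$. So $n\leq d+1$.

If the lines do not form a pencil, the dual of Corollary~\ref{cor:dirac}(i) and Lemma~\ref{lem:PH} give $(\frac13+c)n+1\leq d+1$.
\end{proof}

\section{Arbitrary weights, Theorem~\ref{thm:weights}}\label{sec:weights}

With unequal weights, a small value of $|Q|$ no longer bounds the number of chambers, so Section~\ref{sec:fol} is not available. We show directly that the normals cannot concentrate near a single direction. This makes double vertices rare, and Melchior's relation then leads to a contradiction.

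Suppose that Theorem~\ref{thm:weights} fails. Then there is a sequence of $\eta$-irreducible normalized tight frames $\alpha_i=\sqrt{w_i}\,e_i$ with $\max w_i\to0$ and $Q(w)\to0$. Let $H_i$ be the line with normal $e_i$. We may assume that $\sum w_i\delta_{[e_i]}$ converges weakly to a measure $\mu$.

Write $j\sim i$ if $H_i\cap H_j$ is a double vertex, and put
\[
D_i=\sum_{j\sim i}w_j,\qquad E_i=\sum_{p\in H_i\text{ multiple}}|z(p)|+\sum_{j\sim i}w_j|\cos\theta_{ij}| .
\]
Lemma~\ref{lem:sos} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:err}
\sum_{\text{multiple}}W^2=O(1),\qquad\sum_{\text{multiple}}W|z|\to0,\qquad\sum_iw_iE_i\to0 .
\end{equation}
Group the terms of $\sum_jw_j\cos^2\theta_{ij}=1$ and of $\sum_jw_j=3$ by the vertices on $H_i$, as in the proof of Lemma~\ref{lem:sos}. This gives
\begin{equation}\label{eq:linear}
(\sigma_i-1)w_i+D_i=1+O(E_i).
\end{equation}

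\subsection{Thin lunes}

\begin{proposition}\label{prop:noatoms}
The measure $\mu$ has no atoms.
\end{proposition}

\begin{proof}
Suppose that $x$ is an atom of mass $a>0$. Choose a set $S$ of indices, of total weight $a+o(1)$, whose normals tend uniformly to $x$. Put $b_j=|\sin2\angle(e_j,x)|$.

\emph{Step 1: one lune.} Fix distinct $i,i'\in S$. On the sphere, $H_i$ and $H_{i'}$ bound a lune $L$ of angle $\lambda=o(1)$. We remove the two tips from $L$ and keep its sides. Foliate $L$ by meridians $M_s$, $0\leq s\leq\lambda$.

A line $H_j$ which misses the tips crosses $M_s$ at a distance $t_j(s)$ from the first tip, and at an angle $\theta_j(s)\in(0,\pi)$. We orient the angles so that $dt_j/ds=\sin t_j\cot\theta_j$. As $s$ varies, $\theta_j(s)$ changes by at most $\lambda$. Summing over these lines, define
\[
\Phi(s)=\sum_{j,k}w_jw_k\sin\theta_j\cos\theta_j\sin^2\theta_k\,\sgn(t_j-t_k).
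\]
At $s=0$, fix $k$ and group the indices $j$ by the vertices on $H_i$. A multiple vertex $p$ contributes $\sum w_j\sin\theta_j\cos\theta_j=\frac12\operatorname{Im}z(p)$, up to sign. A double vertex contributes at most $w_j|\cos\theta_{ij}|$ in modulus. So $|\Phi(0)|\leq3E_i$, and likewise $|\Phi(\lambda)|\leq3E_{i'}$.

On the other hand, an unordered pair $\{j,k\}$ contributes
\[
w_jw_k\sin\theta_j\sin\theta_k\sin(\theta_k-\theta_j)\,\sgn(t_j-t_k)
\]
to $\Phi$. The last factor changes only if $H_j$ and $H_k$ meet in $L$. It then changes by $1$ or $2$, in the direction of the sign of $\cot\theta_j-\cot\theta_k$ at the meeting point. This is the sign of $\sin(\theta_k-\theta_j)$. Hence
\[
\sum_{q\in L}\ \sum_{H_j,H_k\ni q}w_jw_k\sin\theta_j\sin\theta_k\,|\sin(\theta_k-\theta_j)|\leq6(E_i+E_{i'})+o(1),
\]
where the angles are measured from the meridian through the vertex $q$. At $q$ we have
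\[
\sum_kw_k\sin\theta_k\sin(\theta_k-\theta_j)=\tfrac12\Bigl(W(q)\cos\theta_j-\operatorname{Re}\bigl(z(q)e^{-\ii\theta_j}\bigr)\Bigr).
\]
Also $|\sin2\theta_j|=b_j+o(1)$ uniformly. Using \eqref{eq:err}, we conclude that
\begin{equation}\label{eq:lune}
\sum_{q\in L\text{ multiple}}W(q)\sum_{H_j\ni q}w_jb_j\leq24(E_i+E_{i'})+o(1),
\end{equation}
uniformly in $i$ and $i'$.

\emph{Step 2: averaging.} Multiply \eqref{eq:lune} by $w_iw_{i'}$ and sum. Double vertices are negligible, because $\sum_{l\in S}\sum_{j\sim l}w_lw_jb_j\to0$ by \eqref{eq:err}. We find that $\sum w_iw_{i'}w_lw_jb_j\to0$, where the sum is over those $i,i',l\in S$ and $j$ for which $H_l\cap H_j$ is a vertex in the thin lune of $i$ and $i'$.

If $b_j$ is bounded away from zero, the lines of $S$ cross $H_j$ within a short arc. Take three lines of $S$ which do not all cross $H_j$ at the same point. Then one of the three crossings lies in the thin lune of the two extreme lines. Therefore, for all $j$ outside a set on which $\sum w_jb_j=o(1)$, a single point of $H_j$ lies on lines of $S$ of total weight $a-o(1)$.

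Such indices $j$ exist, by $\eta$-irreducibility. Any two of the points so obtained share more than one line of $S$, so they coincide. Call the common point $p$, and represent it by a unit vector.

\emph{Step 3: reducibility.} The lines missing $p$ have $\sum w_jb_j=o(1)$. Those among them whose normals tend to $x$ have total weight $o(1)$. So their contribution to $\sum w_j(e_j,x)^2=1$ is $o(1)$. Since $(p,x)\to0$ and $z(p)\to0$, the lines through $p$ contribute $W(p)/2+o(1)$. Hence $W(p)\to2$.

The lines missing $p$ thus have total weight $1+o(1)$, and they satisfy $\sum w_j(e_j,p)^2=1$. So their normals concentrate at $p$. All the other normals are orthogonal to $p$. This contradicts $\eta$-irreducibility in the direction $p$.
\end{proof}

\subsection{Removing the light lines}

By \eqref{eq:err}, all but $o(1)$ of the weight of the pairs meeting at double vertices is carried by nearly orthogonal pairs. Proposition~\ref{prop:noatoms} and Lemma~\ref{lem:atoms} give $\sum w_iD_i\to0$. So there is a set of \emph{typical} indices, of weight $3-o(1)$, on which $E_i+D_i=o(1)$ uniformly. For these indices \eqref{eq:linear} gives $\sigma_iw_i=1+o(1)$.

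Order the lines so that $w_1\geq w_2\geq\cdots$, and put $T_i=\sum_{j>i}w_j$.

\begin{lemma}\label{lem:tail}
There is an index $N\to\infty$ with $w_N\geq1/(2N)$ and $T_N\to0$.
\end{lemma}

\begin{proof}
At a multiple vertex $p\in H_i$, the other lines have total weight at least $w_i-|z(p)|$. Fewer than $i$ vertices on $H_i$ lie on a line of smaller index. For typical $i$ we therefore get
\[
T_i\geq(\sigma_i-i)w_i-E_i\geq1-iw_i-o(1).
\]
Since $\max w_i\to0$, there is a typical $i$ with $T_i=o(1)$. This index satisfies $iw_i\geq1/2$. Let $N$ be the largest index with $Nw_N\geq1/2$. Then $N\geq i$, so $T_N\to0$, and $N\geq1/(2w_N)\to\infty$.
\end{proof}

Let $\mH'=\{H_1,\dots,H_N\}$. From now on, vertices and multiplicities refer to $\mH'$ unless we say otherwise. Let $z'(p)$ be the part of $z(p)$ which comes from $\mH'$, and let $r_i$ be the number of vertices on $H_i$. All lines of $\mH'$ have weight at least $1/(2N)$, so all but $o(N)$ of them are typical.

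Fix a typical $i\leq N$. The sum of $|z'|$ over the original multiple vertices on $H_i$ is at most $E_i+T_N=o(1)$. So all but $o(N)$ of these points have $|z'|=o(1/N)$. Each such point must lie on a second line of $\mH'$. At most $2ND_i=o(N)$ lines of $\mH'$ meet $H_i$ at original double vertices. Consequently
\begin{equation}\label{eq:ri}
r_i=\frac1{w_i}+o(N)\qquad\text{for typical }i\leq N,
\end{equation}
and all but $o(N^2)$ vertices of $\mH'$ satisfy $|z'|=o(1/N)$.

\subsection{Proof of Theorem~\ref{thm:weights}}

\begin{proof}[Proof of Theorem~\ref{thm:weights}]
By \eqref{eq:ri} and the Cauchy--Schwarz inequality, $I(\mH')\geq(\frac13-o(1))N^2$. In particular, $\mH'$ is not a pencil.

At a double vertex of $\mH'$ we have $|z'|\geq2\sqrt{w_iw_j}\,|\cos\theta_{ij}|$. So all but $o(N^2)$ double vertices are formed by nearly orthogonal lines. Each pair of lines of $\mH'$ has weight $w_iw_j\geq1/(4N^2)$. Since $\mu$ has no atoms, Lemma~\ref{lem:atoms} gives $t_2=o(N^2)$. By \eqref{eq:euler}, $\sum_{m\geq4}mt_m\leq4t_2$. Hence
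\begin{equation}\label{eq:triple}
\sum_{m\neq3}mt_m=o(N^2),\qquad t_3\geq\bigl(\tfrac19-o(1)\bigr)N^2 .
\end{equation}

Next we show that the weights take essentially only countably many values. List the vertices $p_1,p_2,\dots$ in order of decreasing multiplicity. Pass to a subsequence along which $m(p_k)/N\to x_k$ for each $k$. Then $x_k\to0$.

By the Szemer\'edi--Trotter theorem \cite{ST}, there are $O(N^2/K^3+N/K)$ vertices of multiplicity at least $K$. A dyadic summation shows that $O(N^2/K+\eps N^2)$ pairs of lines meet at vertices of multiplicity between $K$ and $\eps N$. Combine this with \eqref{eq:triple}, and let $k_N\to\infty$ sufficiently slowly. Then all but $o(N^2)$ pairs of lines meet at a triple vertex or at one of $p_1,\dots,p_{k_N}$. Only $o(N)$ lines pass through two of the latter points.

Now use $\sum_{p\in H_i}(m(p)-1)=N-1$. For all but $o(N)$ lines, it shows that $r_i/N$ is within $o(1)$ of the countable compact set
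\[
\Lambda=\{\tfrac12\}\cup\{\tfrac12(1-x_k):k\geq1\}.
\]
By \eqref{eq:ri}, the same is true of $1/(Nw_i)$.

At most $3N/K$ lines have $Nw_i>K$. So by \eqref{eq:triple} we can fix $K$ such that at least $N^2/10$ triple vertices have the following properties. The three weights satisfy $\frac12\leq Nw\leq K$, the three numbers $1/(Nw)$ are within $o(1)$ of $\Lambda$, and $|z'|=o(1/N)$. At such a vertex, with lines $H_i,H_j,H_l$,
\[
\cos2\theta_{ij}=\frac{w_l^2-w_i^2-w_j^2}{2w_iw_j}+o(1).
\]
So $\cos2\theta_{ij}$ is within $o(1)$ of a fixed countable compact set. The pairs $(i,j)$ in question have total weight at least $1/40$. Therefore $\mu\otimes\mu$ gives positive mass to the pairs whose distance lies in a fixed countable set. This contradicts Proposition~\ref{prop:noatoms} and Lemma~\ref{lem:atoms}.
\end{proof}

\end{document}
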